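\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate{label=(\arabic*), itemsep=2pt, topsep=5pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\PCSP}{\mathrm{PCSP}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\ab}{\mathrm{ab}}

\title{One Level of Cohomological Consistency Subsumes\\
All Finite Tractable Relaxations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
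\noindent We show that for every finite template $\bA$, one fixed level of the
cohomological $k$-consistency algorithm is at least as strong as all finite
tractable relaxations of $\bA$ together. Every instance that it accepts has a
homomorphism to every finite structure $\bC$ that has a weak near-unanimity
polymorphism and satisfies $\bA\to\bC$. Zhuk's recent theorem on universal CSP
algorithms gives such a level for each $\bC$ separately, growing with $|C|$.
Ours depends only on the size and the arity of $\bA$. This yields a new
tractability criterion for promise CSPs: $\PCSP(\bA,\bB)$ is in P as soon as
each no-instance is refuted by some finite tractable relaxation, which may
depend on the instance and may be arbitrarily large. The proof turns the
integral solutions found by the algorithm into exact solutions over free
groups. It uses a Chinese remainder theorem that we derive from Curtis'
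connectivity theorem.
\end{abstract}

\section{Introduction}

For a finite relational structure $\bA$, the constraint satisfaction problem
$\CSP(\bA)$ asks whether a given structure $\bX$ has a homomorphism to $\bA$,
written $\bX\to\bA$. By the theorem of Bulatov~\cite{Bulatov} and
Zhuk~\cite{ZhukDichotomy}, this problem is in P if $\bA$ has a weak
near-unanimity polymorphism, and NP-complete otherwise. We call a finite
structure with such a polymorphism \emph{tractable}.

Lichter and Pago~\cite{LichterPago} examined whether simple algorithms based on
linear equations over $\ZZ$ solve all tractable CSPs. They found a
seven-element template that defeats $\ZZ$-affine $k$-consistency, BLP+AIP,
BA$^k$, and CLAP. They left the question open for \'O~Conghaile's
\emph{cohomological $k$-consistency} algorithm~\cite{OConghaile}.
Zhuk~\cite{ZhukUniversal} has now settled it: this algorithm solves every
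tractable CSP, at a level that is linear in the domain size when the arity is
fixed. He also reports an announcement of the qualitative statement by Peng and
Wu.

Most of these algorithms were designed for \emph{promise CSPs}, and there the
search for a general algorithm continues~\cite{ZhukSingleton,BartoHadekZhuk}.
For finite structures $\bA\to\bB$, the problem $\PCSP(\bA,\bB)$ is to
distinguish $\bX\to\bA$ from $\bX\not\to\bB$. Algorithms for CSPs transfer to
this setting as follows. A \emph{tractable relaxation} of $\bA$ is a finite
tractable structure $\bC$ with $\bA\to\bC$. It \emph{refutes} $\bX$ if
$\bX\not\to\bC$. If some tractable relaxation satisfies $\bC\to\bB$, then
$\PCSP(\bA,\bB)$ is called \emph{finitely tractable}~\cite{AsimiBarto} and is
solved by any algorithm for $\CSP(\bC)$. The smallest such $\bC$ can be much
larger than $\bA$~\cite{KazdaMayrZhuk}, and the level supplied by Zhuk's theorem
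grows with it. Our main result removes the dependence on $\bC$.

\begin{theorem}\label{thm:main}
For all $d,r\geq1$ there is a number $k=k(d,r)$ with the following property.
Let $\bA$ be any structure with at most $d$ elements and arity at most $r$. If
cohomological $k$-consistency for the template $\bA$ accepts $\bX$, then
$\bX\to\bC$ for every tractable relaxation $\bC$ of $\bA$.
\end{theorem}

\noindent By~\cite{LichterPago}, this is false for each of the other four
algorithms named above, already for $\bC=\bA$.

Theorem~\ref{thm:main} shows that one algorithm, which knows only $\bA$, solves
all finitely tractable problems $\PCSP(\bA,\bB)$. It also allows us to exchange
two quantifiers. Finite tractability asks for one relaxation that refutes all
no-instances, but one relaxation per no-instance is enough.

\begin{theorem}\label{thm:pcsp}
Suppose that every finite $\bX$ with $\bX\not\to\bB$ is refuted by some
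tractable relaxation of $\bA$. Then cohomological $k(d,r)$-consistency solves
$\PCSP(\bA,\bB)$, where $d$ and $r$ are the size and the arity of $\bA$. In
particular, $\PCSP(\bA,\bB)$ is in P.
\end{theorem}

\noindent Equivalently, $\PCSP(\bA,\bB)$ is in P whenever
$\bA\to\prod_i\bC_i\to\bB$ for a possibly infinite family of finite tractable
structures $\bC_i$. This hypothesis is strictly weaker than finite
tractability. For example, 1-in-3-SAT versus not-all-equal-SAT is not finitely
tractable~\cite{BBKO}. On each of its no-instances, however, the equations
$x+y+z=1$ have no solution in $\ZZ$, and hence none in some $\ZZ_m$. In this
example, linear algebra over $\ZZ$ handles all moduli at once.
Theorem~\ref{thm:main} does the same for arbitrary tractable relaxations,
including coset-CSPs over all finite groups.

The obstacle to such a result comes from nilpotent groups of large class and
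from the corresponding Maltsev algebras. Zhuk's rounding procedure, in a part
that is joint work with Barto and Kompatscher, attaches a word to every
variable and every constraint. These words must agree in their numbers of
scattered subwords of length up to $|C|/2$, counted modulo certain primes.
Longer subwords are obtained from higher levels of the affine relaxation, and
the symmetries used for rounding can require length $\sqrt{|C|}/2$
\cite[Lemma~2.4]{ZhukUniversal}. Bodirsky~\cite{Bodirsky} finds such words by
computing in $p$-groups, in time exponential in $|C|$. We show that a bounded
level already yields words that agree \emph{exactly}, once inverse letters are
allowed. An \emph{alternating word} is an element
$y_1y_2^{-1}y_3\cdots y_{2n}^{-1}y_{2n+1}$ of a free group, where the $y_i$ are
free generators.

\begin{theorem}\label{thm:words}
For all $d,r\geq1$ there is a number $k_0$ with the following property. Let
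$\bA$ have at most $d$ elements, and let cohomological $k_0$-consistency accept
$\bX$. For a set $S$ of variables, let $\Hh_S$ be the set of surviving partial
homomorphisms with domain $S$. Then there are alternating words $w_S$ over the
alphabets $\Hh_S$, for $|S|\leq r$, such that restricting the letters of $w_S$
to any $S'\subseteq S$ gives $w_{S'}$ in the free group on $\Hh_{S'}$.
\end{theorem}

\noindent Such words serve for all subword lengths and all moduli at once
(Theorem~\ref{thm:palette}). Exact cancellation of this kind has been studied
for single relations, under the name of Catalan identities, by Brakensiek,
Guruswami, Jansen, Lagerkvist, and Wahlstr\"om~\cite{Richness}. Brakensiek,
Guruswami, and Putterman~\cite{Covers} showed by a topological argument that it
is governed by integer linear algebra for ternary relations, and they showed
that this fails in arity four.

Our results do not give an algorithm for all tractable promise CSPs. Nor is the
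algorithm polynomial in the size of $\bA$: our bound on $k(d,r)$ is a tower of
exponentials of height $O(d^r)$. We also do not know whether
Theorem~\ref{thm:pcsp} has a converse.
\begin{description}
\item[Open question:] If some level of cohomological consistency solves
$\PCSP(\bA,\bB)$, is every no-instance refuted by a tractable relaxation of
$\bA$?
\end{description}

\paragraph*{Our Techniques.}
A single integral solution of high level gives words that agree modulo a deep
term of the lower central series (Lemma~\ref{lem:lifting}). This is an integer
analogue of the construction modulo $p$ in~\cite{ZhukUniversal}. Each further
term of the series costs more levels, so this alone cannot give a bounded
level. We therefore change the series. For a partition $P$ of an alphabet, let
$N_P$ be the kernel of the map that sends each letter to its block. We
construct words that agree modulo a deep term of the lower central series of
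$N_P$, for finer and finer partitions $P$. After at most $d^r$ steps, $P$ is
discrete, $N_P$ is trivial, and the words agree exactly
(Section~\ref{sec:words}).

Each step needs an integral solution inside every block of $P$. The algorithm
provides these because it fixes local solutions, which is also why it solves
the counterexample of~\cite{LichterPago}. Each step must also merge the words
that belong to all coarser partitions. For this we prove a Chinese remainder
theorem for free groups, in which the loss of precision is independent of the
group and hence of the instance (Section~\ref{sec:crt}). Its proof uses Curtis'
connectivity theorem~\cite{Curtis}. That intersections of normal subgroups of
free groups carry homotopical information is known from the work of
Wu~\cite{Wu}. Finally, Zhuk's palette polymorphisms turn the words into
homomorphisms (Section~\ref{sec:relaxations}).

\section{Preliminaries}

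We write $[n]=\{1,\dots,n\}$. The universes of $\bA$ and $\bX$ are $A$ and $X$,
and the elements of $X$ are called variables. A \emph{polymorphism} from $\bA$
to $\bB$ is a homomorphism $\bA^n\to\bB$.

\paragraph{The Cohomological $k$-Consistency Algorithm.}
A \emph{system of width $k$} is a family $E$ of non-empty sets
$E_T\subseteq A^T$, for $T\subseteq X$ with $|T|\leq k$, that is closed under
restriction. An \emph{integral solution} of $E$ consists of integers $z_{T,g}$,
for $g\in E_T$, such that
\[
z_{\emptyset,\emptyset}=1\qquad\text{and}\qquad
\sum_{g\in E_T,\ g|_{T'}=g'}z_{T,g}=z_{T',g'}
\quad\text{for all }T'\subseteq T,\ g'\in E_{T'}.
\]
The system is \emph{stable} if all restriction maps $E_T\to E_{T'}$ are
surjective and, for all $S$ and $f\in E_S$, there is an integral solution with
$z_{S,f}=1$ and $z_{S,f'}=0$ for $f'\neq f$. The algorithm starts with the sets
of all homomorphisms $\bX[T]\to\bA$ and deletes partial homomorphisms until
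these conditions hold or some set is empty~\cite{OConghaile,LichterPago}. So it
accepts if and only if there is a stable system of width $k$ that consists of
partial homomorphisms. It accepts whenever $\bX\to\bA$, and it runs in
polynomial time for fixed $\bA$ and $k$.

\begin{lemma}\label{lem:conditioning}
Let $\Hh$ be a stable system of width $k$ and let $f\in\Hh_S$. Then the sets
$\Hh^f_T:=\{h|_T\mid h\in\Hh_{S\cup T},\ h|_S=f\}$ form a stable system of
width $k-|S|$.
\end{lemma}
\begin{proof}
Non-emptiness and surjectivity follow from the surjectivity of the restriction
maps of $\Hh$. For $g\in\Hh^f_U$, take an integral solution $z$ of $\Hh$ that
fixes $f\cup g$. Then $z_{S,f}=1$, and the numbers $z_{S\cup T,f\cup g'}$, for
$g'\in\Hh^f_T$, form an integral solution of $\Hh^f$ that fixes $g$.
\end{proof}

\paragraph{Free Groups.}
The lower central series of a group $N$ is given by $\gamma_1(N)=N$ and
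$\gamma_{j+1}(N)=[\gamma_j(N),N]$. Let $F(Y)$ be the free group on $Y$. Its
\emph{Magnus expansion} is the homomorphism $y\mapsto1+y$ into the units of the
ring of non-commutative power series over $\ZZ$. For a free Abelian group $V$,
let $\Lie_j(V)\subseteq V^{\otimes j}$ be the degree-$j$ part of the Lie ring
generated by $V$ in the tensor ring. We use the following classical
facts~\cite[Chapter~5]{MKS}, \cite{Reutenauer}.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} An element of a free group $N$ lies in $\gamma_j(N)$ if and only
if its Magnus expansion has no terms of degrees $1,\dots,j-1$. The term of
degree $j$ gives an isomorphism
$\gamma_j(N)/\gamma_{j+1}(N)\cong\Lie_j(N^{\ab})$, which is natural in $N$.
\item\label{F2} There is an integer combination $D_j$ of permutations of the
tensor factors such that $\Lie_j(V)=\{x\in V^{\otimes j}\mid D_jx=jx\}$. This is
the Dynkin--Specht--Wever theorem together with the fact that $\Lie_j(V)$ is a
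direct summand of $V^{\otimes j}$.
\end{enumerate}

\paragraph{Alternating Words.}
Let $Y$ be finite and non-empty. Let $G(Y)\leq F(Y)$ be generated by all
$y^{-1}y'$, and let $H(Y)$ be the set of alternating words. For every
$y_0\in Y$, we have $H(Y)=y_0G(Y)$, and $G(Y)$ is free on the elements
$y_0^{-1}y$ with $y\neq y_0$. Exponent sums identify $G(Y)^{\ab}$ with the
vectors in $\ZZ^Y$ of sum $0$. Maps between alphabets are applied to words
letter by letter. In particular, $w|_T$ denotes the result of restricting all
letters of $w$ to $T$.

A set $Y$ is \emph{over $Q$} if it comes with a surjection $Y\to Q$, whose
fibers we denote by $Y_q$. Let $N_Q=N_Q(Y)$ be the kernel of $G(Y)\to G(Q)$. It
is the normal closure in $G(Y)$ of the elements $y^{-1}y'$ with $y,y'$ in a
common fiber. We identify a partition with its set of blocks, so a set over $P$
is also over every partition $Q$ of $P$. For two such partitions, we have
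$N_QN_{Q'}=N_{Q\vee Q'}$, where $Q\vee Q'$ is their finest common coarsening.
For $u,v$ that are both in $H(Y)$ or both in $G(Y)$, we write
\[
u\equiv_{Q,m}v\quad\text{if}\quad u^{-1}v\in\gamma_m(N_Q),
\]
and we let $u\equiv_{Q,0}v$ always hold. Since $\gamma_m(N_Q)$ is normal in
$G(Y)$, this relation is respected by the group operations of $G(Y)$, by
$(u,v)\mapsto u^{-1}v$, and by the right action of $G(Y)$ on $H(Y)$.

Let $Y$ and $Y'$ be over $Q$. A \emph{substitution over $Q$} is a homomorphism
$\rho\colon F(Y)\to F(Y')$ with $\rho(y)\in H(Y'_q)$ for all $q\in Q$ and
$y\in Y_q$. Maps $Y\to Y'$ that preserve fibers are a special case. A
substitution maps $G(Y)$ to $G(Y')$ and $H(Y)$ to $H(Y')$. It commutes with the
maps to $F(Q)$, and therefore preserves $\equiv_{Q,m}$. For
$f\colon Y'\to\ZZ$, let $(\rho^*f)(y)$ be the sum of the values $f(y')$,
weighted by the exponent sums of the letters $y'$ in $\rho(y)$.

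\begin{lemma}\label{lem:leading}
Let $j\geq1$. There is a free Abelian group $Z$, depending only on $Q$ and $j$,
such that for every $Y$ over $Q$, each $u\in\gamma_j(N_Q(Y))$ has a
\emph{leading term} $[u]$, which is a $j$-linear map $(\ZZ^Y)^j\to Z$, with the
following properties.
\begin{enumerate}
\item $[uv]=[u]+[v]$, and $[u]=0$ if and only if $u\in\gamma_{j+1}(N_Q)$.
\item $[\rho(u)](f_1,\dots,f_j)=[u](\rho^*f_1,\dots,\rho^*f_j)$ for every
substitution $\rho$ over $Q$.
\end{enumerate}
If $|Q|=1$, then $Z=\ZZ$ and $[u]$ is the degree-$j$ term of the Magnus
expansion of $u\in F(Y)$.
\end{lemma}
\begin{proof}
The group $G(Y)$ is the fundamental group of the graph with two vertices and
one edge between them for each $y\in Y$. Take the tree that covers the graph
for $Q$, and let $Z_0$ be the free Abelian group on its edges. Replace each
edge of the tree with label $q$ by a bundle of parallel edges indexed by $Y_q$.
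The result is the covering graph with fundamental group $N_Q$. Its first
homology $N_Q^{\ab}$ embeds into its group of $1$-chains, and thus into
$Z_0\otimes\ZZ^Y$. Now~\ref{F1} embeds $\gamma_j(N_Q)/\gamma_{j+1}(N_Q)$ into
$Z_0^{\otimes j}\otimes(\ZZ^Y)^{\otimes j}$. This defines $[u]$, with
$Z=Z_0^{\otimes j}$, and proves~(1).

A substitution lifts to a map of the covering graphs that replaces each edge by
a path inside the corresponding bundle. So it acts on $Z_0\otimes\ZZ^Y$ as the
identity on $Z_0$ and by exponent sums on $\ZZ^Y$. This proves~(2). For
$|Q|=1$, the tree is a single edge, and the last statement follows from the
naturality in~\ref{F1}.
\end{proof}

\noindent The next lemma is a non-commutative form of inclusion--exclusion.

\begin{lemma}\label{lem:gluing}
Let $\Tt$ be a finite non-empty family of finite sets that is closed under
intersection. There is a word $\tau\in H(\Tt)$ such that, for each $T\in\Tt$,
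the map $T'\mapsto T'\cap T$ sends $\tau$ to the letter $T$. Hence, if elements
$z_T$ and endomorphisms $r_T$ of a group satisfy $r_T(z_{T'})=z_{T\cap T'}$,
then the element $z$ obtained by evaluating $\tau$ at $(z_T)_{T\in\Tt}$
satisfies $r_T(z)=z_T$ for all $T$.
\end{lemma}
\begin{proof}
List the sets as $T_1,T_2,\dots$ by non-decreasing size, and let $r_i$ be
induced by intersection with $T_i$. Put $\tau_1=T_1$ and
$\tau_i=\tau_{i-1}\,r_i(\tau_{i-1})^{-1}\,T_i$. Then $r_i(\tau_i)=T_i$. For
$l<i$, the set $T_l\cap T_i$ precedes $T_i$ in the list, so by induction
$r_l(\tau_i)=T_l\,(T_l\cap T_i)^{-1}(T_l\cap T_i)=T_l$. Let $\tau$ be the last
of these words.
\end{proof}

\section{A Chinese Remainder Theorem for Free Groups}\label{sec:crt}

Three cosets of normal subgroups can meet pairwise without having a common
element. We show that in a free group, residues can be merged if they are
compatible to sufficiently high order.

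\begin{theorem}\label{thm:crt}
Let $N_1,\dots,N_s$ be normal subgroups of a free group $G$, let $m\geq1$, and
let $M\geq2^{sm}$. Put $N_I:=\prod_{i\in I}N_i$. Suppose that elements
$g_I\in G$, for $\emptyset\neq I\subseteq[s]$, satisfy
$g_I^{-1}g_J\in\gamma_M(N_J)$ whenever $I\subseteq J$. Then there is a $g\in G$
with $g_{\{i\}}^{-1}g\in\gamma_m(N_i)$ for all $i\in[s]$.
\end{theorem}

The idea is to replace $G$ by a homotopy equivalent simplicial group in which
the normal subgroups are generated by disjoint parts of a basis. There,
Lemma~\ref{lem:gluing} merges residues. Curtis' theorem moves the given
residues into this simplicial group.

We use that simplicial groups are Kan complexes and that surjective
homomorphisms between them are Kan fibrations~\cite{GoerssJardine}. Groups are
regarded as constant simplicial groups. A simplicial group is \emph{free} if it
is free in each degree, on bases that are closed under degeneracies. We need
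the following form of Curtis' theorem.

\begin{theorem}[\cite{Curtis}, see also~\cite{IRS}]\label{thm:curtis}
If $R$ is a connected free simplicial group, then $\pi_q(\gamma_M(R))$ is
trivial for all $q<\log_2M$.
\end{theorem}

Let $\Lambda_i:=\{i\}\times[m]$ and $\Lambda:=\bigcup_i\Lambda_i$. For
$S\subseteq\Lambda$, let $I(S)$ be its projection to $[s]$, and abbreviate
$N_S:=N_{I(S)}$ and, if $S\neq\emptyset$, $g_S:=g_{I(S)}$. For all $i\in[s]$,
$\lambda\in\Lambda_i$, and $u\in N_i$, freely adjoin to $G$ a vertex
$p_{\lambda,u}$ and a $1$-simplex $e_{\lambda,u}$ from $1$ to
$p_{\lambda,u}u^{-1}$. This gives a free simplicial group $\Gamma$. In each
degree, its basis consists of a basis of $G$ and the degeneracies of the
$p_{\lambda,u}$ and $e_{\lambda,u}$. Let $\varepsilon\colon\Gamma\to G$ be the
retraction with $p_{\lambda,u}\mapsto u$ and $e_{\lambda,u}\mapsto1$. It induces
an isomorphism on $\pi_0$.

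Let $K_S$ be the simplicial normal subgroup generated by the $p_{\lambda,u}$
with $\lambda\in S$, and let $\Gamma^S:=\Gamma/K_S$. We have
$\varepsilon(K_S)=N_S$. Let $R^S$ be the kernel of the induced map
$\Gamma^S\to G/N_S$. Note that $G\leq\Gamma^S$ and $N_S\leq R^S$.

\begin{lemma}\label{lem:model}
\begin{enumerate}
\item $\pi_q(\gamma_M(R^S))$ is trivial for all $S$ and all $q<sm$.
\item For $S\subseteq\Lambda'\subseteq\Lambda$, the map
$\Gamma^S\to\lim_{S\subsetneq T\subseteq\Lambda'}\Gamma^T$ is surjective.
\item If a vertex $z$ of $\Gamma$ lies in $K_{\{\lambda\}}$ for all
$\lambda\in\Lambda_i$, then $\varepsilon(z)\in\gamma_m(N_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $\pi_0(\Gamma^S)=G/N_S$. So $R^S$ is the identity component of
$\Gamma^S$ and is connected. A Schreier transversal of $N_S$ in $G$ is also a
Schreier transversal of $R^S$ in $\Gamma^S$ in every degree, and the resulting
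Schreier bases are closed under degeneracies. Hence $R^S$ is free and
Theorem~\ref{thm:curtis} applies.

(2) For $S=\Lambda'$ the limit is trivial. Otherwise, fix a degree, and identify
$\Gamma^T$ with the image of the retraction $\kappa_T$ that kills the basis
elements $p_{\lambda,u}$ with $\lambda\in T$ and fixes the others. An element
$(z_T)_T$ of the limit satisfies $\kappa_T(z_{T'})=z_{T\cup T'}$.
Lemma~\ref{lem:gluing}, applied to the complements of the sets $T$, gives a
preimage.

(3) In degree $0$, the group $K_{\Lambda_i}$ is free on the conjugates of the
$p_{\lambda,u}$, $\lambda\in\Lambda_i$, by words in the remaining basis
elements. The retraction $\kappa_{\{\lambda\}}$ kills the generators with index
$\lambda$, fixes the others, and kills $z$. So every non-constant monomial in
the Magnus expansion of $z\in K_{\Lambda_i}$ contains a generator for each of
the $m$ indices. By~\ref{F1}, $z\in\gamma_m(K_{\Lambda_i})$, and the claim
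follows by applying $\varepsilon$.
\end{proof}

\begin{lemma}\label{lem:realize}
Let $\Lambda'\subseteq\Lambda$ and let $\sigma$ be a standard simplex. For
$S\subseteq\Lambda'$, let $Z_S\subseteq\sigma$ be a contractible simplicial
subset, except that $Z_\emptyset$ may be empty, and let
$\varphi_S\colon Z_S\to\Gamma^S$ be a simplicial map. Suppose that for
$S\subseteq T$ we have $Z_S\subseteq Z_T$ and
$\varphi_T|_{Z_S}=\varphi_S\bmod K_T$. Then there is a map
$\Phi\colon\sigma\to\Gamma$ with $\Phi|_{Z_S}\bmod K_S=\varphi_S$ for all $S$.
\end{lemma}
\begin{proof}
We extend the $\varphi_S$ to compatible maps $\Phi_S\colon\sigma\to\Gamma^S$, by
decreasing $|S|$. The maps already chosen give a map from $\sigma$ to
$\lim_{S\subsetneq T\subseteq\Lambda'}\Gamma^T$, and $\varphi_S$ lifts it on
$Z_S$. The map in Lemma~\ref{lem:model}(2) is a Kan fibration and the inclusion
$Z_S\subseteq\sigma$ is a weak equivalence, so the lift extends to $\sigma$. If
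$Z_S$ is empty, a lift exists by surjectivity. Take $\Phi=\Phi_\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crt}]
Order the set $\{0\}\cup\Lambda$, and write $\sigma_S$ for the simplex with
vertex set $S$. We first construct maps
\[
\varphi_S\colon\sigma_S\to g_S\gamma_M(R^S)\subseteq\Gamma^S
\qquad(\emptyset\neq S\subseteq\Lambda)
\]
that are compatible as in Lemma~\ref{lem:realize}, by increasing $|S|$. If
$S\subseteq\Lambda_i$, let $\varphi_S$ be constant with value $g_{\{i\}}$. For
any other $S$, the maps $\varphi_{S'}$ with $\emptyset\neq S'\subsetneq S$
define $\varphi_S$ on the boundary of $\sigma_S$. They take values in
$g_S\gamma_M(R^S)$, because $R^{S'}$ maps into $R^S$ and
$g_{S'}^{-1}g_S\in\gamma_M(N_S)\leq\gamma_M(R^S)$. The boundary is a sphere of
dimension $|S|-2<sm$, so the map extends to $\sigma_S$ by
Lemma~\ref{lem:model}(1).

Lemma~\ref{lem:realize}, with $Z_S=\sigma_S$, now gives a map
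$\Phi\colon\sigma_\Lambda\to\Gamma$. The composition $\varepsilon\Phi$ is
constant, and we let $g$ be its value.

Fix $i$, and let $\psi:=g_{\{i\}}^{-1}\cdot\Phi|_{\sigma_{\Lambda_i}}$. Then
$\psi$ maps $\sigma_S$ into $K_S$ for each non-empty $S\subseteq\Lambda_i$. We
apply Lemma~\ref{lem:realize} again, now with $\Lambda'=\Lambda_i$ and
\[
\sigma=\sigma_{\{0\}\cup\Lambda_i},\qquad Z_\emptyset=\sigma_{\Lambda_i},\qquad
Z_S=\sigma_{\Lambda_i}\cup\sigma_{\{0\}\cup S}\quad(S\neq\emptyset).
\]
We prescribe $\psi\bmod K_S$ on $\sigma_{\Lambda_i}$ and the constant $1$ on
$\sigma_{\{0\}\cup S}$. The two simplices meet in $\sigma_S$, so $Z_S$ is
contractible and the prescriptions agree. In the resulting simplex of $\Gamma$,
the vertex $0$ lies in $K_{\{\lambda\}}$ for all $\lambda\in\Lambda_i$. Its image
under $\varepsilon$ is the value $g_{\{i\}}^{-1}g$ of $\varepsilon\psi$. By
Lemma~\ref{lem:model}(3), this element lies in $\gamma_m(N_i)$.
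\end{proof}

\section{From Integral Solutions to Exact Words}\label{sec:words}

In this section we prove Theorem~\ref{thm:words}, for an arbitrary stable system
$\Hh$. Let $\Omega:=A^X$ be the set of all assignments, and fix $a_0\in A$. We
embed $A^T$ into $\Omega$ by assigning $a_0$ to the variables outside $T$. Let
$r_T\colon\Omega\to\Omega$ reset all these variables to $a_0$.

\subsection{Approximate Words}

For $g\in A^T$, let $\ind_g\colon\Omega\to\ZZ$ be the indicator function of the
extensions of $g$. We call $|T|$ its \emph{width}. Let $\Ff_n\leq\ZZ^\Omega$ be
generated by the indicators of width at most $n$. The indicators of the partial
assignments that avoid $a_0$ form a basis of $\ZZ^\Omega$, and those of width at
most $n$ span $\Ff_n$. So $\Ff_n$ is a direct summand.

Let $E$ be a system of width at least $n$. An indicator $\ind_g$ with
$g\in A^T\setminus E_T$ is a \emph{violation}. It vanishes on $E_{T'}$ for all
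$T'\supseteq T$. Let $\Ii_n$ be the group of all $f\in\Ff_n$ such that a
non-zero multiple of $f$ is an integer combination of violations of width at
most $n$.

\begin{lemma}\label{lem:projection}
If $E$ has an integral solution, then there is a linear map
$\theta_n\colon\Ff_n\to\Ff_n$ with $\theta_n1=1$, $\theta_n\Ii_n=0$, and
$f-\theta_nf\in\Ii_n$ for all $f\in\Ff_n$.
\end{lemma}
\begin{proof}
Extend the solution by zeros to vectors $z_T\in\ZZ^{A^T}$. By
Lemma~\ref{lem:gluing}, they are the marginals of one vector in $\ZZ^\Omega$.
Pairing with this vector is a linear form $\lambda$ on $\Ff_n$ with
$\lambda(1)=1$ and $\lambda(\Ii_n)=0$. The group $(\ker\lambda)/\Ii_n$ is
finitely generated and torsion-free, so $\Ii_n$ has a complement $J$ in
$\ker\lambda$. Let $\theta_n$ be the projection onto $\ZZ\cdot1\oplus J$ along
$\Ii_n$.
\end{proof}

We will use this map through the following observation. Let $\Phi$ be a
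$j$-linear map from $\Ff_n^j$ to a torsion-free Abelian group. Suppose that
$\Phi$ vanishes on all tuples of indicators of width at most $n$ that include a
violation. Then $\Phi$ vanishes whenever one argument lies in $\Ii_n$. Replacing
the arguments one at a time gives
\begin{equation}\label{eq:telescope}
\Phi(f_1,\dots,f_j)=\Phi(\theta_nf_1,\dots,\theta_nf_j).
\end{equation}

\begin{lemma}\label{lem:lifting}
Let $M\geq2$, $k\geq1$, and $n=M!\,k$. Let $E$ be a system of width at least $n$
that has an integral solution. Let $\lambda\colon\Ff_n\to\ZZ$ be linear, with
$\lambda(1)=1$ and $\lambda(\Ii_n)=0$. Then there are words $v_T\in H(E_T)$, for
$|T|\leq k$, such that each $g\in E_T$ has exponent sum $\lambda(\ind_g)$ in
$v_T$, and
\[
v_T|_{T'}\in v_{T'}\,\gamma_M(G(E_{T'}))\qquad\text{for all }T'\subseteq T.
\]
\end{lemma}
\begin{proof}
Put $n_j:=n/(j-1)!$. For $j=2,\dots,M$, we construct a word $W\in H(\Omega)$
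whose vector of exponent sums induces $\lambda$ on $\Ff_n$ and that satisfies
\begin{equation}\label{eq:invariant}
W|_T\in H(E_T)\,\gamma_j(G(A^T))\qquad\text{for all }|T|\leq n_j.
\end{equation}
For $j=2$, extend $\lambda$ to $\ZZ^\Omega$. The extension is the pairing with a
vector of sum $1$, and we let $W$ be any alternating word with these exponent
sums. The exponent sums of $W|_T$ vanish outside $E_T$, which
gives~\eqref{eq:invariant}.

Now assume~\eqref{eq:invariant} for some $j<M$. Write $e:=n_{j+1}=n_j/j$ and
$\theta:=\theta_e$. Let $\Phi$ be the degree-$j$ term of the Magnus expansion of
$W$, regarded as a $j$-linear form on $\Ff_e$. Define
\[
\Psi(f_1,\dots,f_j):=\Phi(f_1,\dots,f_j)-\Phi(\theta f_1,\dots,\theta f_j).
\]
Let $V$ be the group of linear forms on $\Ff_e$ that vanish on the constant
function $1$.

\begin{claim}
$\Psi\in\Lie_j(V)$.
\end{claim}
\noindent To see this, let $f_1,\dots,f_j$ be indicators of width at most $e$,
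one of them a violation. They depend only on a set $T$ of at most $n_j$
variables. Write $W|_T=vu$ with $v\in H(E_T)$ and $u\in\gamma_j(G(A^T))$. The
degree-$j$ term of $vu$ is that of $v$ plus $[u]$. The term of $v$ involves only
letters from $E_T$, on which the violation vanishes. So $\Phi$ agrees with $[u]$
on every permutation of $(f_1,\dots,f_j)$.

By~\ref{F2}, $D_j\Phi-j\Phi$ therefore vanishes on all such tuples.
Applying~\eqref{eq:telescope} to this form gives $D_j\Psi=j\Psi$. Moreover,
$[u]$ lies in the $j$-th tensor power of the vectors of sum $0$. Hence $\Phi$
vanishes if one argument is in $\Ii_e$ and another one is $1$. Since
$\theta1=1$, replacing the arguments one at a time shows that $\Psi$ vanishes if
some argument is $1$. Thus $\Psi\in V^{\otimes j}$, and the claim follows
from~\ref{F2}.

Because $\Ff_e$ is a direct summand of $\ZZ^\Omega$, the natural map
$G(\Omega)^{\ab}\to V$ is surjective. By the claim and~\ref{F1}, there is a
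$U\in\gamma_j(G(\Omega))$ such that $[U]$ restricts to $\Psi$. We replace $W$ by
$WU^{-1}$, which has the same exponent sums.

Let $|T|\leq e$ and write $W|_T=vu$ as before, so that $(WU^{-1})|_T=vu'$ with
$u'=u\cdot(U|_T)^{-1}$. If $g_1,\dots,g_j\in A^T$ are not all in $E_T$, then
\[
[u'](\ind_{g_1},\dots,\ind_{g_j})=(\Phi-\Psi)(\ind_{g_1},\dots,\ind_{g_j})
=\Phi(\theta\ind_{g_1},\dots,\theta\ind_{g_j})=0.
\]
So $[u']$ involves only letters from $E_T$. Let $c_T\colon A^T\to E_T$ be any
retraction. Then $c_T(u')\in\gamma_j(G(E_T))$ has the same leading term as $u'$.
This proves~\eqref{eq:invariant} for $j+1$.

Finally, take the word $W$ for $j=M$ and put $v_T:=c_T(W|_T)$.
By~\eqref{eq:invariant}, $v_T\in W|_T\,\gamma_M(G(A^T))$. So $v_T$ has the
required exponent sums, and $v_{T'}^{-1}\cdot v_T|_{T'}\in\gamma_M(G(A^{T'}))$.
This element is fixed by $c_{T'}$, and therefore lies in $\gamma_M(G(E_{T'}))$.
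\end{proof}

\subsection{Refining the Partition}

Let $P$ be a finite set. A \emph{system over $P$} of width $K$ consists of
systems $E^p$ of width $K$, for $p\in P$, each of which has an integral
solution. We put
\[
E_T:=\{(p,g)\mid p\in P,\ g\in E^p_T\}\subseteq P\times A^T.
\]
These sets are over $P$, and restriction acts on the second component. For a
partition $Q$ of $P$, a \emph{$(Q,m)$-solution of width $k$} is a family of
words $s_T\in H(E_T)$, for $|T|\leq k$, with $s_T|_{T'}\equiv_{Q,m}s_{T'}$ for
all $T'\subseteq T$. We identify $P$ with its partition into singletons and
call all other partitions \emph{proper}. The next lemma is the inductive step of
our construction. Its constants do not depend on the number of variables.

\begin{lemma}\label{lem:refine}
For all $\ell,k,m\geq1$ there are $K\geq k$ and $M\geq m$ with the following
property. Let $E$ be a system over $P$ of width $K$, where $|P|\leq\ell$.
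Suppose that for each proper partition $Q$ we are given a $(Q,M)$-solution $s^Q$
of width $K$, and that $s^Q_T\equiv_{Q',M}s^{Q'}_T$ whenever $Q'$ is coarser
than $Q$. Then there is a $(P,m)$-solution $t$ of width $k$ such that
$t_T\equiv_{Q,m}s^Q_T$ for all proper $Q$ and all $|T|\leq k$.
\end{lemma}
\begin{proof}
The set $P$ has at most $\ell^\ell$ partitions. Put $M:=2^{m\ell^\ell}$ and
$b_m:=k$. Put $b_j:=m\,M!\,b_{j+1}$ for $j=m-1,\dots,0$, and $K:=M!\,b_0$. For
$j=0,\dots,m$, we construct a $(P,M)$-solution $t^j$ of width $b_j$ such that
\begin{equation}\label{eq:approx}
t^j_T\equiv_{Q,j}s^Q_T\qquad\text{for all proper $Q$ and all }|T|\leq b_j.
\end{equation}
Then $t:=t^m$ is as required. For $j=0$, Condition~\eqref{eq:approx} is empty.
We obtain $t^0$ by applying Lemma~\ref{lem:lifting} to one of the systems $E^p$
and to the form $f\mapsto(\theta_Kf)(\alpha)$, for any $\alpha\in\Omega$. If
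$|P|=1$, we are done. Otherwise, suppose that $t^j$ is given for some $j<m$, and
put $n:=M!\,b_{j+1}$. We merge the errors of $t^j$ into one word over
$\Omega_P:=P\times\Omega$, and then turn this word into a correction.

\smallskip\noindent\emph{Merging the errors.}
For $|T|\leq b_j$, let $\delta^Q_T:=(t^j_T)^{-1}s^Q_T\in G(E_T)$. Since
$N_P\leq N_Q$, we have
\[
\delta^Q_T\equiv_{Q,j}1,\qquad
\delta^Q_T|_{T'}\equiv_{Q,M}\delta^Q_{T'},\qquad
\delta^Q_T\equiv_{Q',M}\delta^{Q'}_T
\]
for $T'\subseteq T$ and $Q'$ coarser than $Q$. Regard these words as elements of
$G(\Omega_P)$. Let $\tau$ be the word from Lemma~\ref{lem:gluing} for the family
of all sets of at most $b_j$ variables, and let $U^Q$ be its value at
$(\delta^Q_T)_T$. The maps $r_T$ preserve the fibers over $P$, so the lemma
applies in $G(\Omega_P)/\gamma_M(N_Q)$. As $\tau$ does not depend on $Q$, we get
\begin{equation}\label{eq:merged}
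U^Q\equiv_{Q,j}1,\qquad
U^Q|_T\equiv_{Q,M}\delta^Q_T\ \text{ in }G(P\times A^T),\qquad
U^Q\equiv_{Q',M}U^{Q'}.
\end{equation}
We apply Theorem~\ref{thm:crt} to the free group $G(\Omega_P)$ and the subgroups
$N_Q$ for proper $Q$. For a non-empty set $I$ of proper partitions, we take
$g_I:=U^{\bigvee I}$. The theorem gives a $U\in G(\Omega_P)$ with
$U\equiv_{Q,m}U^Q$ for all proper $Q$.

\smallskip\noindent\emph{The correction.}
Let $\theta^p$ be the map $\theta_n$ for the system $E^p$. For each letter
$(p,\alpha)\in\Omega_P$, apply Lemma~\ref{lem:lifting} to $E^p$ and the form
$f\mapsto(\theta^pf)(\alpha)$. Denote the resulting words by
$\rho_T(p,\alpha)\in H(\{p\}\times E^p_T)$. This defines substitutions
$\rho_T\colon F(\Omega_P)\to F(E_T)$ over $P$, for $|T|\leq b_{j+1}$. On every
letter, $\rho_T$ followed by restriction to $T'$ agrees with $\rho_{T'}$ up to
$\equiv_{P,M}$, because $G(\{p\}\times E^p_{T'})\leq N_P$. So the same holds on
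$G(\Omega_P)$, and
\[
t^{j+1}_T:=t^j_T\cdot\rho_T(U)
\]
is a $(P,M)$-solution of width $b_{j+1}$. We have
$\rho_T(U)\equiv_{Q,m}\rho_T(U^Q)$ and $j+1\leq m$. Hence~\eqref{eq:approx} for
$j+1$ follows from the next claim.

\begin{claim}
$\rho_T(U^Q)\equiv_{Q,j+1}\delta^Q_T$ for all proper $Q$ and all
$|T|\leq b_{j+1}$.
\end{claim}
\noindent For $j=0$, both sides have the same image in $G(Q)$ as $U^Q$. For
$j\geq1$, both sides lie in $\gamma_j(N_Q)$, and we compare their leading terms.
Let $\Ff$ be the group of functions on $\Omega_P$ that lie in $\Ff_n$ on each
fiber over $P$. Let $\theta\colon\Ff\to\Ff$ act as $\theta^p$ on the fiber of
$p$. A function $f$ on $E_T$ extends by zero to $P\times A^T$ and so defines an
element $\tilde f\in\Ff$. By the choice of the exponent sums, we have
$\rho_T^*f=\theta\tilde f$.

The group $\Ff$ is generated by the indicators of pairs $(p,g)$, where $g$
assigns at most $n$ variables. Any $j$ of them depend only on the $P$-component
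and a set $T'$ of at most $jn\leq b_j$ variables. By~\eqref{eq:merged} and
Lemma~\ref{lem:leading}, the value of $[U^Q]$ on them equals the value of
$[\delta^Q_{T'}]$ on their restrictions to $E_{T'}$. This value is $0$ if
$\ind_g$ is a violation of $E^p$ for one of the pairs $(p,g)$. As
in~\eqref{eq:telescope}, $[U^Q]$ is therefore unchanged when $\theta$ is applied
to its arguments. Thus
\[
[\rho_T(U^Q)](f_1,\dots,f_j)
=[U^Q](\theta\tilde f_1,\dots,\theta\tilde f_j)
=[U^Q](\tilde f_1,\dots,\tilde f_j)
=[\delta^Q_T](f_1,\dots,f_j),
\]
and the claim follows from Lemma~\ref{lem:leading}(1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:words}}\label{sec:proof-words}

Put $\ell:=d^r$, $k_\ell:=3r$, and $m_\ell:=1$. For $i=\ell,\dots,1$, let $K_i$
and $M_i$ be the numbers that Lemma~\ref{lem:refine} gives for
$(\ell,k_i,m_i)$, and put $k_{i-1}:=K_i+3r$ and $m_{i-1}:=M_i$. Let $\Hh$ be a
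stable system of width at least $k_0$, where $|A|\leq d$.

A \emph{view} $P$ is a set $S_P$ of at most $r$ variables together with a
partition of $\Hh_{S_P}$. We identify it with its set of blocks, so
$|P|\leq\ell$. For $T\supseteq S_P$ and $h\in\Hh_T$, let $P(h)$ be the block that
contains $h|_{S_P}$. In this way, $\Hh_T$ is a set over $P$.

Write $P\succeq Q$ if $Q(h)$ is a function of $P(h)$ for
$h\in\Hh_{S_P\cup S_Q}$. Since restrictions are surjective, this can be tested on
any larger set of variables as well, and so $\succeq$ is transitive. Two views
with $P\succeq Q$ and $Q\succeq P$ are \emph{equivalent}. We fix one
\emph{representative} in each equivalence class. For a representative $P$, the
representatives $Q\preceq P$ correspond bijectively to the partitions of the set
$P$, and $\preceq$ corresponds to being coarser. Those with $Q\neq P$ correspond
to the proper partitions and satisfy $|Q|<|P|$.

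For every representative $P$, we construct words $s^P_T\in H(\Hh_T)$, for
$T\supseteq S_P$ with $|T|\leq k_{|P|}$, such that
\begin{equation}\label{eq:views}
s^P_T|_{T'}\equiv_{Q,m_{|P|}}s^Q_{T'}
\qquad\text{for all representatives $Q\preceq P$ and all }
S_Q\subseteq T'\subseteq T.
\end{equation}
This includes the case $Q=P$. We use induction on $i=|P|$.

For $p\in P$, let $E^p_T:=\bigcup_{f\in p}\Hh^f_T$. By
Lemma~\ref{lem:conditioning}, this is a system over $P$ of width $K_i$. For
$U\supseteq T\cup S_P$, we have the map
\[
\Hh_U\to E_T,\qquad h\mapsto(P(h),h|_T).
\]
These maps commute with restriction. They preserve the fibers over $Q$ whenever
$Q\preceq P$ and $S_Q\subseteq U$.

Let $Q\prec P$ be a representative and let $|T|\leq K_i$. Define
$\hat s^Q_T\in H(E_T)$ as the image of $s^Q_U$ for $U=T\cup S_P\cup S_Q$.
By~\eqref{eq:views} for $Q$, any larger set $U$ of size at most $k_{i-1}$ gives
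the same word up to $\equiv_{Q,M_i}$. Hence $\hat s^Q$ is a $(Q,M_i)$-solution of
width $K_i$. For $Q'\preceq Q$, we apply~\eqref{eq:views} on the set
$T\cup S_P\cup S_Q\cup S_{Q'}$, which has size at most $k_{i-1}$. This gives
$\hat s^Q_T\equiv_{Q',M_i}\hat s^{Q'}_T$.

So Lemma~\ref{lem:refine} yields a $(P,m_i)$-solution $t$ of width $k_i$ with
$t_T\equiv_{Q,m_i}\hat s^Q_T$. For $T\supseteq S_P$, the map $\Hh_T\to E_T$ is a
bijection, and we let $s^P_T$ be the word that corresponds to $t_T$.
Condition~\eqref{eq:views} holds for $Q=P$ because $t$ is a $(P,m_i)$-solution.
For $Q\prec P$ and $T\supseteq S_P\cup S_Q$, we have
$s^P_T\equiv_{Q,m_i}s^Q_T$, and~\eqref{eq:views} follows from the same condition
for $Q$. This completes the induction.

It remains to read off the words $w_S$. For $|S|\leq r$, let $P$ be the
representative of the view that partitions $\Hh_S$ into singletons. For
$T\supseteq S\cup S_P$, the restriction map $\Hh_T\to\Hh_S$ has the same fibers
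as $P$. So two words in $H(\Hh_T)$ that are related by $\equiv_{P,1}$ have the
same restriction to $S$. By~\eqref{eq:views}, the word
\[
w_S:=s^P_T|_S
\]
is therefore the same for all $T\supseteq S\cup S_P$ with $|T|\leq3r$. Now let
$S'\subseteq S$, and let $Q$ be the representative that belongs to $S'$. Then
$Q\preceq P$. For $T=S\cup S_P\cup S_Q$, Condition~\eqref{eq:views} gives
$s^P_T\equiv_{Q,1}s^Q_T$. Hence
$w_S|_{S'}=s^P_T|_{S'}=s^Q_T|_{S'}=w_{S'}$. \qed

\section{Finite Tractable Relaxations}\label{sec:relaxations}

We now round the exact words to homomorphisms. The rounding follows
Zhuk~\cite{ZhukUniversal}, in the presentation of
Bodirsky~\cite[Section~3]{Bodirsky}. What is new is that its input is available
for all parameters at one level.

Let $N,c\geq1$. Two tuples $u,v\in Y^b$ are \emph{$(N,c)$-equivalent} if they
contain the same letters and every word of length at most $c$ occurs in them
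equally often as a scattered subword, modulo $N$. A sequence of $n$ blocks from
$Y^b$ is a \emph{palette tuple} if every letter that occurs in it fills some
block entirely. We say that $(\bA,\bB)$ has \emph{$(N,c)$-palette polymorphisms}
if the following holds for all $n,b\geq1$ with $b\equiv1\pmod N$. There is a
homomorphism $h\colon\bA^{nb}\to\bB$ that takes the same value on any two
palette tuples whose corresponding blocks are $(N,c)$-equivalent.

\begin{theorem}[{Zhuk~\cite[Corollary~5.32]{ZhukUniversal}; see
\cite[Theorem~3.2 and Lemma~3.3]{Bodirsky}}]\label{thm:zhuk}
For every finite tractable structure $\bC$, there are $N,c\geq1$ such that
$(\bC,\bC)$ has $(N,c)$-palette polymorphisms.
\end{theorem}

\noindent For $|C|\geq2$, one can take $c=\lfloor|C|/2\rfloor$ and let $N$ be
the product of the primes up to $|C|$.

\begin{lemma}\label{lem:positive}
Let $E$ be a system of width $r$ with surjective restriction maps, and let
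$w_S\in H(E_S)$ satisfy $w_S|_{S'}=w_{S'}$ for all $S'\subseteq S$. Let
$N,c\geq1$ and $e:=N\cdot c!$. For every sufficiently large $b\equiv1\pmod e$,
there are tuples $u_S\in(E_S)^b$ such that $u_S|_{S'}$ and $u_{S'}$ are
$(N,c)$-equivalent for all $S'\subseteq S$.
\end{lemma}
\begin{proof}
Consider the Magnus expansion modulo $N$ and modulo all terms of degree greater
than $c$. It commutes with maps between alphabets. For a word without inverse
letters, its coefficients count scattered subwords. It sends $y^e$ to $1$,
because $N$ divides $\binom ei=\frac ei\binom{e-1}{i-1}$ for $1\leq i\leq c$.

In $w_S$, replace each $y^{-1}$ by $y^{e-1}$, and append $y^e$ for every
$y\in E_S$. The resulting length is $1$ modulo $e$, so we can reach length $b$
by appending further factors $y^e$. These changes preserve the truncated
expansion. By surjectivity, $u_S|_{S'}$ and $u_{S'}$ both contain all letters of
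$E_{S'}$.
\end{proof}

\noindent Put $k(d,r):=k_0+1$, with $k_0$ from Section~\ref{sec:proof-words}.

\begin{theorem}\label{thm:palette}
Let $\bA$ have at most $d$ elements and arity at most $r$. Suppose that
$(\bA,\bB)$ has $(N,c)$-palette polymorphisms for some $N$ and $c$. If
cohomological $k(d,r)$-consistency for $\bA$ accepts $\bX$, then $\bX\to\bB$.
\end{theorem}
\begin{proof}
Let $\Hh$ be a stable system of partial homomorphisms of width $k_0+1$. Let
$f_1,\dots,f_n$ list the elements of all sets $\Hh_{\{x\}}$ with $x\in X$. By
Lemma~\ref{lem:conditioning}, each $\Hh^{f_i}$ is a stable system of width
$k_0$. We apply Theorem~\ref{thm:words}, in the form proved for stable systems,
and then Lemma~\ref{lem:positive} to each of them, with a common length $b$. This
gives tuples $u^i_S\in(\Hh^{f_i}_S)^b$ for $i\in[n]$ and $|S|\leq r$. Let
$h\colon\bA^{nb}\to\bB$ be an $(N,c)$-palette polymorphism. Identify
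$\Hh_{\{x\}}$ with a subset of $A$, and define
\[
\varphi(x):=h\big(u^1_{\{x\}},\dots,u^n_{\{x\}}\big).
\]
The argument is a palette tuple. Indeed, each of its letters is some
$f_i\in\Hh_{\{x\}}$, and this letter fills the $i$-th block because
$\Hh^{f_i}_{\{x\}}=\{f_i\}$.

Let $(x_1,\dots,x_s)\in R^{\bX}$ and $S:=\{x_1,\dots,x_s\}$. Each of the $nb$
letters of $u^1_S,\dots,u^n_S$ is a partial homomorphism, and so gives a tuple
in $R^{\bA}$. Applying $h$ to these tuples yields a tuple in $R^{\bB}$, whose
entry for $x\in S$ is $h(u^1_S|_{\{x\}},\dots,u^n_S|_{\{x\}})$. The blocks of
this argument are $(N,c)$-equivalent to the blocks $u^i_{\{x\}}$. In particular,
they contain the same letters, so they also form a palette tuple. Hence the
entry equals $\varphi(x)$, and $\varphi$ is a homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\bC$ be a tractable relaxation of $\bA$, and let $N$ and $c$ be given by
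Theorem~\ref{thm:zhuk}. Maps between alphabets preserve palette tuples and
$(N,c)$-equivalence. So composing with a homomorphism $\bA\to\bC$ in each
argument shows that $(\bA,\bC)$ has $(N,c)$-palette polymorphisms. Now apply
Theorem~\ref{thm:palette}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pcsp}]
The algorithm accepts if $\bX\to\bA$. If $\bX\not\to\bB$, then some tractable
relaxation refutes $\bX$, and the algorithm rejects by Theorem~\ref{thm:main}.
\end{proof}

Finally, we verify the reformulation given in the introduction. If
$\bA\to\prod_i\bC_i\to\bB$ and $\bX\not\to\bB$, then some $\bC_i$ refutes $\bX$.
Conversely, assume the hypothesis of Theorem~\ref{thm:pcsp}, and take the
product of all tractable relaxations of $\bA$, one from each isomorphism class.
Each finite substructure of this product maps to all of them, and hence to
$\bB$. Since $\bB$ is finite, the whole product maps to $\bB$ by compactness.

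\section{Conclusion}

For a fixed template $\bA$, every instance that can be refuted by passing to a
finite tractable CSP is rejected at one level of cohomological consistency. In
particular, unless $\mathrm{P}=\mathrm{NP}$, every NP-hard $\PCSP(\bA,\bB)$ has
a no-instance that maps to all tractable relaxations of $\bA$.

Theorem~\ref{thm:palette} shows that the hierarchy collapses on all promise CSPs
that can be rounded by palette polymorphisms, whatever the modulus and the
subword length. A positive answer to our open question would extend this
collapse to every promise CSP that the hierarchy solves. It would also describe
the power of the hierarchy in purely algebraic terms. The true growth of
$k(d,r)$ is open as well. Our tower arises because Curtis' theorem is applied
once for each possible number of blocks, and we have no evidence that this loss
is necessary.

\end{document}
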